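# The exact minimax rate in Darcy's inverse problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the conductivity $f$ in $\nabla\cdot(f\nabla u)=g$ from noisy values of $u$. The domain is any smooth bounded domain in dimension $d\ge2$, and $g$ is any smooth positive source. We show that the minimax $L^2$ rate is $n^{-\alpha/(2\alpha+d+3)}$ over large Hölder balls of smoothness $\alpha$. Over large Sobolev balls it is $(\log n/n)^{\alpha/(2\alpha+d+3)}$, and the logarithm is necessary. One estimator attains both rates adaptively. Following an idea of Lepski, we tune it in an auxiliary linear problem and transfer the result to the nonlinear one.

## 1. Introduction

### 1.1 The problem

Let $d\ge2$, let $\Omega\subset\mathbb R^d$ be a bounded connected domain with $C^\infty$ boundary, and let $g\in C^\infty(\bar\Omega)$ be known and strictly positive. After a dilation we assume $|\Omega|=1$. For $f>0$ let $u_f$ solve
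$$\nabla\cdot(f\nabla u_f)=g\ \text{ in }\Omega,\qquad u_f=0\ \text{ on }\partial\Omega .$$
All results hold in both of the standard observation models.

- **(R)** $Y_i=u_f(X_i)+\varepsilon_i$ for $i\le 2n$, where the $X_i$ are uniform on $\Omega$, the $\varepsilon_i$ are $N(0,1)$, and all are independent.
- **(W)** $dY=u_f\,dx+(2n)^{-1/2}dW$, where $W$ is Gaussian white noise.

The factor 2 is only for sample splitting. Write $\|\cdot\|$ for the $L^2(\Omega)$ norm. For a function space $E$ put
$$\mathcal F(E,M)=\{f:\ f\ge 1/M,\ \|f\|_E\le M\},\qquad 
\mathcal R_n(\mathcal F)=\inf_{\hat f}\sup_{f\in\mathcal F}\big(\mathbb E_f\|\hat f-f\|^2\big)^{1/2}.$$
Besov spaces on $\Omega$ are defined by restriction from $\mathbb R^d$. They include the Sobolev space $H^\alpha=B^\alpha_{2,2}\subset B^\alpha_{2,\infty}$ and the Hölder–Zygmund space $\mathcal C^\alpha=B^\alpha_{\infty,\infty}$.

### 1.2 Best previous results

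This model is a standard test case for nonlinear statistical inverse problems [4, 10].

**Global results.** Nickl, van de Geer and Wang [11] found the minimax rate for estimating $u_f$. For $f$ itself, the best known upper bound over Sobolev balls is
$$n^{-(\alpha-1)/(2\alpha+d+2)}.\tag{1}$$
It goes back to [11]. Wang [17] attains it for integers $\alpha>1+d/2$ with a polynomial-time estimator, and also gives an adaptive version.

**Local results.** Reiß and Wang [12] identified the minimax polynomial $L^2$ rate up to logarithmic factors. Their result is for the ball, over local Hölder–Zygmund classes around the constant conductivity. I know [12] only through its description in [9], and I claim no priority for the polynomial exponent in that special case. Liu, Chang and Hu [9] treat linear functionals of $f$ when $u_f$ has a single nondegenerate critical point.

### 1.3 New results

Put
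$$\gamma=\frac{\alpha}{2\alpha+d+3}.$$

**Theorem 1 (upper bounds).** Fix an integer $m\ge3$. There is an estimator $\hat f$, depending only on the data and on $(n,\Omega,g,m)$, with the following property. Let $2\le p\le\infty$, $1+d/p<\alpha<m/2$ and $M\ge1$. For large $n$, uniformly over $f\in\mathcal F(B^\alpha_{p,\infty},M)$, the risk $(\mathbb E_f\|\hat f-f\|^2)^{1/2}$ is at most

- **(a)** $Cn^{-\gamma}$ if $p>2$;
- **(b)** $C(\log n/n)^{\gamma}$ if $p=2$;
- **(c)** $Cn^{-\gamma}$ if $p=2$ and, for a fixed $\kappa\in(0,1]$, $f$ also satisfies $|\{|\nabla u_f|\le t\}|\le Mt^{1+\kappa}$ for all $t>0$.

For the lower bounds define
$$\mathcal U_p(f_0,\eta)=\{f_0+a:\ a\in C_c^\infty(\Omega),\ |a|\le f_0/2,\ \|a\|_{B^\alpha_{p,1}}\le\eta\}.$$

**Theorem 2 (lower bounds).** Let $2\le p\le\infty$ and $\alpha>1+d/p$.

- **(a)** For every positive $f_0\in C^\infty(\bar\Omega)$ and every $\eta>0$, we have $\mathcal R_n(\mathcal U_p(f_0,\eta))\gtrsim n^{-\gamma}$.
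- **(b)** Let $p=2$. For every $\Omega$, $g$ and integer $N>\alpha$, there is a positive $f_0\in C^N(\bar\Omega)$ such that $\mathcal R_n(\mathcal U_2(f_0,\eta))\gtrsim(\log n/n)^{\gamma}$ for every $\eta>0$.

**Corollary 3.** For every $\Omega$ and $g$, and all $M\ge M_0(\Omega,g,\alpha)$,
$$\mathcal R_n\big(\mathcal F(\mathcal C^\alpha,M)\big)\asymp n^{-\frac{\alpha}{2\alpha+d+3}}\qquad(\alpha>1),$$
$$\mathcal R_n\big(\mathcal F(H^\alpha,M)\big)\asymp\Big(\frac{\log n}{n}\Big)^{\frac{\alpha}{2\alpha+d+3}}\qquad(\alpha>1+d/2).$$
If $f_0$ is smooth and all critical points of $u_{f_0}$ are nondegenerate, the minimax rate on a sufficiently small $H^\alpha$ ball around $f_0$ is $n^{-\gamma}$.

This improves (1) by a power of $n$. For example, when $d=2$ and $\alpha=3$ the exponent rises from $1/5$ to $3/11$. Compared with the local result described above, the rates here are global, hold for all domains and sources, have no logarithmic gap, and are attained adaptively. No assumption is made on the critical set of $u_f$.

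### 1.4 Method

Lepski [8] proposed selecting a tuning parameter in an easy *Problem A*, by a rule valid for an abstract loss, and using it in a different *Problem B*. An inequality between the errors of the two problems transfers the guarantee.

Our Problem B is estimation of $f$. Put $b=\nabla u_f$, $q=\Delta u_f$ and $\theta=\log f$. The equation becomes
$$b\cdot\nabla f+qf=g,\qquad\text{equivalently}\qquad q=g/f-b\cdot\nabla\theta.\tag{2}$$
Our Problem A is the linear problem of estimating $(b,q)$. Its loss charges an error of the form $b\cdot\nabla v$ in $q$ essentially only the size of $v$.

This choice has two effects at bandwidth $s$. By (2), the bias in $q$ is $s^\alpha$ instead of $s^{\alpha-1}$. Also, noise averages along streamlines, so its variance $n^{-1}s^{-d-4}$ is multiplied by $s/(s+|b|)$. Lemma 6 shows that this weak loss still controls the error in $f$.

The selection rule is that of [8], which builds on [5, 7]. The last step of the estimator is a least-squares plug-in as in [17]. The weighted energy identity follows [6, 11], and the commutator bound is in the spirit of [1]. Section 5 uses the method of characteristics, as in [13].

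## 2. Preliminaries

In Sections 2–4, $f\in\mathcal F(B^\alpha_{p,\infty},M)$ is as in Theorem 1, $u=u_f$, and $n$ is large. Constants may depend on $\Omega,g,m,\alpha,p,M,\kappa$, but not on $f$ or $n$. The outer unit normal is $\nu$.

**Lemma 4.** There are constants $\beta\in(0,1)$ and $\lambda,c,C>0$ such that:

1. $f,\theta,g/f$ and $b$ have norm at most $C$ in $B^\alpha_{p,\infty}$ and in $C^{1+\beta}(\bar\Omega)$;
2. $q+\lambda|b|^2\ge c$ in $\Omega$, and $b\cdot\nu\ge c$ on $\partial\Omega$;
3. $|\{|b|\le t\}|\le Ct$ for all $t>0$.

*Proof.* (1) Take $\beta<\min(1,\alpha-1-d/p)$, so that $B^\alpha_{p,\infty}\subset C^{1+\beta}$. The Schauder estimates [2, Ch. 6] bound $u$ in $C^{2+\beta}$.

We use two standard facts, valid for $s>0$ (see [14, Chs. 3–5] and [15, §4.3]). First, $B^s_{p,\infty}\cap L^\infty$ is an algebra and is stable under smooth compositions. Second, the inverse Dirichlet Laplacian maps $B^s_{p,\infty}$ boundedly into $B^{s+2}_{p,\infty}$.

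The first fact bounds $\theta$ and $g/f$. By (2), a bound on $b$ in $B^s_{p,\infty}$ gives one on $q$ in $B^{\min(s,\alpha-1)}_{p,\infty}$, and hence one on $b$ in $B^{\min(s+1,\alpha)}_{p,\infty}$. Start at $s=1$ and iterate.

(2) By (2), $q+\lambda|b|^2\ge g/f-|\nabla\theta|^2/(4\lambda)$, so it suffices to take $\lambda$ large. Hopf's lemma gives $b\cdot\nu>0$. If this bound were not uniform, the Arzelà–Ascoli theorem would give a limit pair $(f,u)\in C^{1+\beta}\times C^{2+\beta}$ that solves the problem and violates Hopf's lemma.

(3) By parts 1 and 2 there are $t_1,r_1,c_1>0$ with the following property. If $|b(x)|\le t_1$, then $B(x,r_1)\subset\Omega$, and for some $i$ we have $\partial_ib_i\ge c_1$ throughout this ball. On each line in direction $i$ within the ball, the set $\{|b_i|\le t\}$ has length at most $2t/c_1$. A bounded number of these balls cover $\{|b|\le t_1\}$. Fubini's theorem gives the claim for $t\le t_1$, and it is trivial for larger $t$. ∎

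We therefore always have
$$|\{|b|\le t\}|\lesssim t^{1+\kappa},\tag{3}$$
where we set $\kappa=0$ in cases (a) and (b) of Theorem 1.

We also use the moment inequality of [3, Prop. 3.1]. Let $\xi_i$ be independent centred vectors in a separable Hilbert space with norm $|\cdot|$. Put $S=|\sum\xi_i|$ and $\sigma^2=\sup_{|\psi|\le1}\sum\mathbb E\langle\psi,\xi_i\rangle^2$. There is a universal $C_0$ such that, for $k\ge2$,
$$(\mathbb ES^k)^{1/k}\le C_0\Big[\mathbb ES+\sqrt k\,\sigma+k\big(\mathbb E\max_i|\xi_i|^k\big)^{1/k}\Big].\tag{4}$$
For a centred Gaussian vector, (4) holds without the last term, by Gaussian concentration.

## 3. The estimator

Split the data into two independent experiments of size $n$. In model (W), do this by adding and subtracting an independent white noise. This randomisation can be averaged out at the end, by Jensen's inequality.

For a function $G$, write $Y(G)=n^{-1}\sum Y_iG(X_i)$, or $Y(G)=\int G\,dY$, computed from the second experiment. Write $Y'(G)$ for the same quantity in the first. Both have mean $\int Gu$.

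**Kernels.** Since $\partial\Omega$ is smooth, we can choose $t_0>0$, finitely many $\pi_l\in C_c^\infty(\mathbb R^d)$ with $\sum\pi_l=1$ on $\bar\Omega$, and probability densities $\phi_l\in C_c^\infty(B(0,1))$, such that
$$x+ty\in\Omega\quad\text{for }x\in\bar\Omega\cap\operatorname{supp}\pi_l,\ \ y\in\operatorname{supp}\phi_l,\ \ 0<t\le t_0 .$$
For $s\le t_0/m$ put
$$K_s(x,z)=\sum_l\pi_l(x)\sum_{i=1}^m(-1)^{i+1}\binom mi(is)^{-d}\phi_l\Big(\frac{z-x}{is}\Big).$$
Then $K_s(x,\cdot)\in C_c^\infty(\Omega)$ for $x\in\bar\Omega$. The kernel vanishes for $|x-z|>ms$, and its derivatives of order $k$ are $O(s^{-d-k})$.

Let $\delta_yF=F(\cdot+y)-F$. The smoothing error is
$$D_sF(x):=\int K_s(x,z)F(z)\,dz-F(x)=(-1)^{m+1}\sum_l\pi_l(x)\int\phi_l(y)\,\delta_{sy}^mF(x)\,dy.\tag{5}$$
Define
$$G_s(z)=\big(-\nabla_zK_s(\cdot,z),\ \Delta_zK_s(\cdot,z)\big)\in L^2(\Omega)^d\times L^2(\Omega).$$
Integration by parts gives $\int G_su=(b+D_sb,\ q+D_sq)$.

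**Step 1: the loss.** Let $\rho=2^{-J}$ be the largest dyadic number not exceeding $n^{-1/(d+5)}$. Let the pilot $\tilde b$ be the first component of $Y'(G_\rho)$. For $\eta\in L^2(\Omega)$ define
$$\|\eta\|_*^2=\inf\big\{\|v\|^2+\rho^2\|\nabla v\|^2+\|r\|^2:\ \eta=\tilde b\cdot\nabla v+r,\ v\in H^1(\Omega)\big\}.$$
This is a quotient of a Hilbert norm, so it is a Hilbert norm. It satisfies
$$\|\eta\|_*\le\|\eta\|\le(1+\|\tilde b\|_\infty/\rho)\|\eta\|_*.$$
Problem A is to estimate $A=(b,q)$ in the Hilbert norm
$$\ell(b',q')=(\|b'\|^2+\|q'\|_*^2)^{1/2}.$$

**Step 2: estimators for Problem A.** We allow more smoothing where the flow is slow. Fix a smooth nonincreasing $\vartheta$ equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Put $\vartheta_0=1$, $\vartheta_j=\vartheta(2^j|\tilde b|)$ for $1\le j\le J$, and $\vartheta_{J+1}=0$.

The functions $\chi_j=\vartheta_j-\vartheta_{j+1}$, $0\le j\le J$, form a partition of unity. Each $\chi_j$ is supported in
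$$Z_j=\{x\in\Omega:\ 2^{-j-1}\le|\tilde b(x)|\le2^{1-j}\},$$
where the upper constraint is omitted for $j=0$ and the lower one for $j=J$. Each point lies in at most three sets $Z_j$.

Let $\mathcal H$ be the set of nondecreasing sequences $h=(h_0,\dots,h_J)$ of dyadic numbers in $[\rho,(\log n)^{-4}]$. It is closed under the coordinatewise maximum $\vee$, and $|\mathcal H|\le\binom{2J+1}{J+1}\le2\rho^{-2}\le n$. Put
$$G_h=\sum_j\chi_jG_{h_j},\qquad \hat A_h=Y(G_h),\qquad V(h)=\int_\Omega\ell(G_h(z))^2\,dz .$$

**Step 3: selection in Problem A.** Let $\tilde\sigma=1+\operatorname{diam}(\Omega)(1+\|\tilde b\|_\infty)$, and set
$$\Psi_0(h)=\frac{eC_0}{\sqrt n}\Big(\tilde\sigma\sqrt{V(h)}+h_0^{-(d+3)/2}\Big),\qquad\Psi(h)=\max_{h'\in\mathcal H}\Psi_0(h\vee h'),$$
$$\hat R(h)=\max_{h'\in\mathcal H}\big[\ell(\hat A_{h\vee h'}-\hat A_{h'})-2\Psi(h')\big]_+ .$$
Let $\hat h$ minimise $\hat R(h)+2\Psi(h)$, with ties broken in a fixed order.

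**Step 4: estimators for Problem B.** Let $(\bar b_h,\bar q_h)$ be the $\ell$-projection of $\hat A_h$ onto the nonempty closed convex set
$$\mathcal K=\Big\{(b',q'):\ \|b'-\tilde b\|_\infty\le\rho,\ \ \|\nabla(b'-\tilde b)\|_\infty\le\tfrac1{\log n},\ \ \|q'-\nabla\cdot\tilde b\|_\infty\le\tfrac d{\log n}\Big\}.$$
Define
$$\hat f_h=\arg\min_{w\in H^1(\Omega)}\ \|\bar b_h\cdot\nabla w+\bar q_hw-g\|^2+n^{-1}\|w\|_{H^1}^2.\tag{6}$$
The final estimator is $\hat f=\hat f_{\hat h}$.

## 4. Proof of Theorem 1

### 4.1 The pilot

**Lemma 5.** The event
$$\mathcal E_1=\{\|\tilde b-b\|_\infty\le\rho,\ \ \|\nabla(\tilde b-b)\|_\infty\le1/\log n\}$$
has probability $1-O(n^{-3})$.

*Proof.* Let $j\in\{0,1\}$. By (5) and Lemma 4, the bias of $\nabla^j\tilde b$ is uniformly $O(\rho^{1+\beta-j})$.

In model (R), the summands $Y_i\nabla_x^j\nabla_zK_\rho(x,X_i)$ have $k$-th absolute moments at most $k!\,(C\rho^{-d-1-j})^k\rho^d$. Apply Bernstein's inequality on a grid of mesh $n^{-3}$. Between grid points, use the Lipschitz bound $O(n^2)$, which holds when $\max|Y_i|\le n$. With probability $1-O(n^{-3})$ this gives
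$$\|\nabla^j(\tilde b-\mathbb E\tilde b)\|_\infty\lesssim\rho^{-1-j-d/2}\sqrt{\log n/n}\asymp\rho^{3/2-j}\sqrt{\log n}.$$
In model (W), the same bound follows from Dudley's entropy bound and Gaussian concentration. The total errors for $j=0$ and $j=1$ are thus $o(\rho)$ and $o(1/\log n)$. ∎

Until the last step of the proof we condition on the first experiment and assume $\mathcal E_1$. Then $A\in\mathcal K$, $\|\tilde b\|_{C^1}\lesssim1$, and $1+\|u\|_\infty^2\le\tilde\sigma^2\lesssim1$.

### 4.2 Transfer from Problem A to Problem B

**Lemma 6.** For every $h\in\mathcal H$ and every outcome of the second experiment,
$$\|\hat f_h-f\|\lesssim\ell(\hat A_h-A)+n^{-1/2}.$$

*Proof.* Drop the index $h$. Put $\mathsf e=\ell(\hat A-A)$ and $Tw=\bar b\cdot\nabla w+\bar qw$.

For $w\in H^1(\Omega)$, the divergence theorem gives
$$\int_\Omega(Tw)\,w\,e^{-\lambda u}=\frac12\int_{\partial\Omega}w^2\,\bar b\cdot\nu+\int_\Omega w^2e^{-\lambda u}\Big[\bar q-\frac12\nabla\cdot\bar b+\frac\lambda2\,\bar b\cdot b\Big].$$
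Both $(\bar b,\bar q)$ and $(b,q)$ lie in $\mathcal K$. So the bracket equals $\frac12(q+\lambda|b|^2)+O(1/\log n)$, and $\bar b\cdot\nu\ge c-2\rho>0$. Lemma 4 and the Cauchy–Schwarz inequality give
$$\|w\|\lesssim\|Tw\|\qquad(w\in H^1(\Omega)).\tag{7}$$

Projection onto $\mathcal K$ does not increase the $\ell$-distance to $A$. Hence we can write $\bar q-q=\tilde b\cdot\nabla v+r$ with
$$\|\bar b-b\|+\|v\|+\rho\|\nabla v\|+\|r\|\lesssim\mathsf e.$$
Put $w^*=f(1-v)$. By (2),
$$Tw^*-g=(\bar b-b)\cdot\nabla f+fr+f\,(\tilde b-\bar b)\cdot\nabla v-v\,Tf .$$
Since $\|\tilde b-\bar b\|_\infty\le\rho$ and $\|Tf\|_\infty\lesssim1$, we get $\|Tw^*-g\|\lesssim\mathsf e$. Moreover,
$$n^{-1/2}\|w^*\|_{H^1}\lesssim n^{-1/2}(1+\mathsf e/\rho)\lesssim n^{-1/2}+\mathsf e.$$
Comparing $\hat f_h$ with $w^*$ in (6) gives $\|T\hat f_h-g\|\lesssim\mathsf e+n^{-1/2}$. Now apply (7) to $\hat f_h-w^*$, and use $\|w^*-f\|\lesssim\mathsf e$. ∎

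### 4.3 Two properties of the loss

**Lemma 7 (localisation).** If $\eta_j=\tilde b\cdot\nabla v_j+r_j$ for $0\le j\le J$, then
$$\Big\|\sum_j\chi_j\eta_j\Big\|_*^2\lesssim\sum_j\int_{Z_j}\big(v_j^2+\rho^2|\nabla v_j|^2+r_j^2\big).$$
In particular, $\|\sum_j\chi_j\eta_j\|_*^2\lesssim\sum_j\|\eta_j\|_*^2$.

*Proof.* We have $|\nabla\vartheta_j|\lesssim2^j\le1/\rho$, and $\nabla\vartheta_j$ vanishes unless $|\tilde b|\le2^{1-j}$. Therefore $(\rho+|\tilde b|)|\nabla\chi_j|\lesssim1$. Use the decomposition
$$\sum_j\chi_j\eta_j=\tilde b\cdot\nabla\Big(\sum_j\chi_jv_j\Big)+\sum_j\big(\chi_jr_j-v_j\,\tilde b\cdot\nabla\chi_j\big)$$
and the bounded overlap of the sets $Z_j$. ∎

**Lemma 8 (averaging along streamlines).** Let $z\in\Omega$ and $0<s\le1$. If $\eta\in C^\infty_c(\mathbb R^d)$ is supported in $\bar B(z,ms)$, then
$$\|\eta\|_*^2\lesssim\frac{s}{s+|\tilde b(z)|}\int_{\mathbb R^d}\big(\eta^2+\rho^2|\nabla\eta|^2\big).$$

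*Proof.* Extend $\tilde b|_{\bar\Omega}$ to a $C^1$ field on $\mathbb R^d$ whose Lipschitz constant is at most a constant $L_0\ge1$. Let $\Phi_t$ be the flow of $-\tilde b$, and define $\tau$ by $e^{L_0\tau}=3/2$. Put
$$v=\int_0^\tau(1-t/\tau)\,\eta\circ\Phi_t\,dt,\qquad r=\frac1\tau\int_0^\tau\eta\circ\Phi_t\,dt .$$
Since $\tilde b\cdot\nabla(\eta\circ\Phi_t)=-\partial_t(\eta\circ\Phi_t)$, integration by parts in $t$ gives $\eta=\tilde b\cdot\nabla v+r$.

We claim that, for every $x$, the set $I_x=\{t\in[0,\tau]:\Phi_tx\in\bar B(z,ms)\}$ satisfies
$$|I_x|\lesssim\frac s{s+|\tilde b(z)|}.$$
This is trivial if $|\tilde b(z)|\le2L_0ms$. Otherwise $|\tilde b(y)|\ge|\tilde b(z)|/2$ for all $y$ in the ball. For $t\le\tau$, Gronwall's inequality gives $|\tilde b(\Phi_ty)-\tilde b(y)|\le|\tilde b(y)|/2$, and hence $|\Phi_ty-y|\ge t|\tilde b(z)|/4$. So $I_x$ has diameter at most $8ms/|\tilde b(z)|$, which proves the claim.

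The derivatives of $\Phi_t$ and $\Phi_t^{-1}$ are bounded for $t\le\tau$. By Cauchy–Schwarz,
$$\big(v^2+\rho^2|\nabla v|^2+r^2\big)(x)\lesssim|I_x|\int_0^\tau\big(\eta^2+\rho^2|\nabla\eta|^2\big)(\Phi_tx)\,dt .$$
Integrate in $x$ and change variables. ∎

### 4.4 Bias

**Lemma 9.** For $\rho\le s\le t_0/m$ there is a decomposition $D_sq=\tilde b\cdot\nabla v_s+r_s$ such that
$$e_s:=|D_sb|+|v_s|+\rho|\nabla v_s|+|r_s|\quad\text{satisfies}\quad\|e_s\|_{L^p}\lesssim s^\alpha .$$

*Proof.* Extend $b,\theta,g/f$ to $\mathbb R^d$ with bounded $B^\alpha_{p,\infty}$ norms. The extensions are bounded in $C^1$. Recall that $\|\delta_y^kF\|_{L^p}\lesssim|y|^a\|F\|_{B^a_{p,\infty}}$ when $k>a>0$. Thus (5) gives
$$\|D_sb\|_{L^p}+\|D_s\theta\|_{L^p}+\|D_s(g/f)\|_{L^p}+s\|D_s\nabla\theta\|_{L^p}\lesssim s^\alpha .$$
In $c'_s:=\nabla D_s\theta-D_s\nabla\theta$ the derivative falls only on the $\pi_l$, so $\|c_s'\|_{L^p}\lesssim s^\alpha$.

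The discrete Leibniz rule reads
$$\delta_y^m(b\cdot\nabla\theta)-b\cdot\delta_y^m\nabla\theta=\sum_{k=1}^m\binom mk\,\delta_y^kb\cdot(\delta_y^{m-k}\nabla\theta)(\cdot+ky).$$
If $k>\alpha$, the $k$-th term has $L^p$ norm at most $C\|\delta_y^kb\|_{L^p}\|\nabla\theta\|_\infty\lesssim|y|^\alpha$. If $1\le k\le\alpha$, then $m-k>\alpha$, and the norm is at most
$$C\|\delta_y^kb\|_\infty\|\delta_y^{m-k}\nabla\theta\|_{L^p}\lesssim|y|\cdot|y|^{\alpha-1}.$$
Hence $c_s:=D_s(b\cdot\nabla\theta)-b\cdot D_s\nabla\theta$ satisfies $\|c_s\|_{L^p}\lesssim s^\alpha$.

By (2), the required decomposition holds with
$$v_s=-D_s\theta,\qquad r_s=D_s(g/f)-c_s+b\cdot c_s'+(b-\tilde b)\cdot\nabla v_s .$$
The bound follows because $\|\nabla v_s\|_{L^p}\lesssim s^{\alpha-1}$ and $\|b-\tilde b\|_\infty\le\rho\le s$. ∎

The conditional mean of $\hat A_h$ is $\Lambda_h=A+\sum_j\chi_j(D_{h_j}b,D_{h_j}q)$. In $\Lambda_{h\vee h'}-\Lambda_{h'}$, only indices with $h_j'<h_j$ contribute, and they involve only bandwidths at most $h_j$.

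Let $s$ range over dyadic numbers in $[\rho,h_J]$, and put $U_s=\bigcup_{j:h_j\ge s}Z_j$. Lemmas 7 and 9, bounded overlap and Hölder's inequality give
$$\begin{aligned}\mathcal B(h)^2&:=\ell(\Lambda_h-A)^2+\max_{h'}\ell(\Lambda_{h\vee h'}-\Lambda_{h'})^2\\&\lesssim\sum_j\sum_{s\le h_j}\int_{Z_j}e_s^2\ \lesssim\ \sum_{s\le h_J}s^{2\alpha}|U_s|^{1-2/p}.\end{aligned}\tag{8}$$

### 4.5 Stochastic error

**Lemma 10.** For all $h\in\mathcal H$,
$$\Psi(h)^2\lesssim\frac1n\Big[h_0^{-d-3}+\sum_{j=0}^Jh_j^{-d-3}(2^{-j}+h_j)^\kappa\Big].\tag{9}$$
Moreover, the event $\mathcal E_2=\{\ell(\hat A_h-\Lambda_h)\le\Psi_0(h)\text{ for all }h\in\mathcal H\}$ has conditional probability at least $1-n^{-3}$.

*Proof.* The first component of $G_h(z)$ contributes $O((J+1)h_0^{-d-2})=O(h_0^{-d-3})$ to $V(h)$.

The second component is $\sum_j\chi_j\Delta_zK_{h_j}(\cdot,z)$. Its $j$-th term vanishes unless $z$ lies in
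$$N_j=\{z\in\Omega:\operatorname{dist}(z,Z_j)\le mh_j\}.$$
On $N_j$ we have $h_j+|\tilde b(z)|\asymp h_j+2^{-j}$, because $\tilde b$ is bounded and Lipschitz and $2^{-J}\le h_j$. Since $\|b-\tilde b\|_\infty\le h_j$, (3) gives $|N_j|\lesssim(h_j+2^{-j})^{1+\kappa}$. By Lemmas 7 and 8, the second component contributes at most a constant times
$$\sum_j|N_j|\,\frac{h_j}{h_j+2^{-j}}\,h_j^{-d-4}\lesssim\sum_jh_j^{-d-3}(2^{-j}+h_j)^\kappa .$$
This proves (9) for $\Psi_0$. The right side of (9) decreases in each $h_j$, so (9) also holds for $\Psi$.

Next apply (4) to $S=\ell(\hat A_h-\Lambda_h)$ with $k=4\log n$. Put $t_h=n^{-1/2}h_0^{-(d+3)/2}$. The three terms are bounded as follows.

- Since $\ell$ is a Hilbert norm, $\mathbb ES\le\tilde\sigma\sqrt{V(h)/n}$.
- Since $\ell\le\|\cdot\|$, a linear functional of $\ell$-norm at most 1 is the $L^2$ pairing with some $\psi$ satisfying $\|\psi\|\le1$. By Schur's test, $z\mapsto\langle\psi,G_h(z)\rangle_{L^2}$ has $L^2$ norm $O((J+1)h_0^{-2})$. Hence
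$$\sqrt k\,\sigma\lesssim(\log n)^{3/2}h_0^{(d-1)/2}\,t_h=o(t_h),$$
because $d\ge2$ and $h_0\le(\log n)^{-4}$.
- The last term occurs only in model (R). We have $\sup_z\ell(G_h(z))\lesssim(J+1)h_0^{-2-d/2}$ and $(\mathbb E\max_i|Y_i|^k)^{1/k}\lesssim\sqrt{\log n}$. So this term is $O((\log n)^{5/2}(n\rho)^{-1/2}t_h)=o(t_h)$.

These bounds are uniform in $h$, so $(\mathbb ES^k)^{1/k}\le\Psi_0(h)/e$ for large $n$. Markov's inequality gives $\mathbb P(S>\Psi_0(h))\le n^{-4}$. A union bound over $|\mathcal H|\le n$ elements finishes the proof. ∎

### 4.6 Conclusion

We follow the argument of [8, Theorem 1]. On $\mathcal E_2$ we have $\hat R(h)\le\mathcal B(h)$. For any $h$, pass through $\hat A_{h\vee\hat h}$ and use the definition of $\hat h$:
$$\ell(\hat A_{\hat h}-\hat A_h)\le\hat R(h)+2\Psi(\hat h)+\hat R(\hat h)+2\Psi(h)\le2\hat R(h)+4\Psi(h).$$
Hence $\ell(\hat A_{\hat h}-A)\le3\mathcal B(h)+5\Psi(h)$. By Lemma 6, on $\mathcal E_1\cap\mathcal E_2$,
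$$\|\hat f-f\|\lesssim\min_{h\in\mathcal H}\{\mathcal B(h)+\Psi(h)\}+n^{-1/2}.\tag{10}$$
It remains to choose $h$. In each case below $s_*$ is dyadic, and $\rho\le s_*\le(\log n)^{-4}$ for large $n$ because $\alpha>1$.

**Case (b).** Take $h_j\equiv s_*\asymp(\log n/n)^{1/(2\alpha+d+3)}$. By (8) and (9),
$$\mathcal B(h)^2+\Psi(h)^2\lesssim s_*^{2\alpha}+\frac{\log n}{n}s_*^{-d-3}\asymp(\log n/n)^{2\gamma}.$$

**Case (c).** Take $h_j\equiv s_*\asymp n^{-1/(2\alpha+d+3)}$. Since $\kappa>0$, we have $\sum_j(2^{-j}+s_*)^\kappa\lesssim1+Js_*^\kappa\lesssim1$. Thus $\mathcal B(h)^2+\Psi(h)^2\lesssim n^{-2\gamma}$.

**Case (a).** Take the same $s_*$ as in case (c). Fix an integer $N>2\alpha+d+3$ with $N(1-2/p)>2\alpha$, and set $h_j=s_*2^{\lfloor j/N\rfloor}$. Then $h_J\le s_*\rho^{-1/N}$ is polynomially small, so $h\in\mathcal H$. By (9),
$$\Psi(h)^2\lesssim Nn^{-1}s_*^{-d-3}\lesssim n^{-2\gamma}.$$
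For $1\le i\le J/N$ we have $U_{2^is_*}\subset\{|b|\le3\cdot2^{-iN}\}$. Therefore (3) and (8) give
$$\mathcal B(h)^2\lesssim s_*^{2\alpha}\Big(1+\sum_{i\ge1}2^{i(2\alpha-N(1-2/p))}\Big)\lesssim n^{-2\gamma}.$$

Finally, comparison with $w=0$ in (6) shows that $\|\hat f\|^2\le n\|g\|^2$ always. The complement of $\mathcal E_1\cap\mathcal E_2$ has probability $O(n^{-3})$, so it contributes $O(n^{-2})$ to the mean squared error. Theorem 1 follows from (10). ∎

## 5. A potential with a critical hypersurface

The logarithm in Theorem 2(b) comes from potentials for which Lemma 4(3) is sharp. Such potentials exist on every domain.

**Proposition 11.** For every integer $N\ge2$ there is a positive $f_0\in C^N(\bar\Omega)$ such that $u_0=u_{f_0}$ is smooth and, after a translation, $u_0(x)=c_0+c_1x_1^2$ near $0\in\Omega$, with $c_1>0$.

*Proof.* For a function $w$, let $\lambda_-(w)(x)\ge0$ be the negative part of the smallest eigenvalue of $\nabla^2w(x)$. We first construct a smooth $u_0$ of the required local form, with $u_0=0$ and $\partial_\nu u_0>0$ on $\partial\Omega$, such that
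$$\Delta u_0>N\lambda_-(u_0)\quad\text{at every critical point.}\tag{11}$$
We then solve for $f_0$.

*Step 1: a Morse function.* Let $\Delta u_1=1$ with $u_1=0$ on $\partial\Omega$. By Hopf's lemma $\partial_\nu u_1>0$. Take $\chi\in C_c^\infty(\Omega)$ equal to 1 near the critical set of $u_1$. By Sard's theorem, $\nabla u_1$ has an arbitrarily small regular value $\xi$. For such $\xi$, the function $u_2=u_1-\chi(x)\,\xi\cdot x$ has finitely many critical points $x^{(i)}$, all nondegenerate, and $\Delta u_2>0$. So each Hessian $\nabla^2u_2(x^{(i)})$ has a positive eigenvalue, with a unit eigenvector $e^{(i)}$.

*Step 2: enforcing (11).* Take a smooth vector field, compactly supported in $\Omega$, equal to $\langle x-x^{(i)},e^{(i)}\rangle e^{(i)}$ near each $x^{(i)}$. Let $\Theta$ be its time-$T$ flow and put $u_3=u_2\circ\Theta$. The critical points are unchanged. At each of them the chosen eigenvalue is multiplied by $e^{2T}$ and the others are unchanged. So $u_3$ satisfies (11) for large $T$.

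*Step 3: flattening a minimum.* The minimum of $u_3$ is interior and nondegenerate. Translate it to $0$. On a small ball $B=B(0,r)$ we have $\nabla^2u_3\ge4c_1I$ for some $c_1>0$. Put
$$P=u_3(0)+c_1r^2/4+c_1x_1^2 .$$
Then $u_3-P=-c_1r^2/4$ at $0$, and $u_3-P>c_1r^2/4$ near $\partial B$. Let $\Gamma$ be smooth and convex, with $\Gamma(t)=\max(t,0)$ for $|t|\ge c_1r^2/8$. Define $u_0=P+\Gamma(u_3-P)$ in $B$ and $u_0=u_3$ elsewhere.

The function $u_0$ is smooth and equals $P$ near $0$. In $B$,
$$\nabla^2u_0\ge(1-\Gamma')\nabla^2P+\Gamma'\nabla^2u_3,\qquad0\le\Gamma'\le1.$$
So in $B$ the Hessian is positive semidefinite with positive trace, and (11) holds for $u_0$.

*Step 4: the conductivity.* By (11) and compactness, there are $\lambda,c>0$ with
$$\Delta u_0-N\lambda_-(u_0)+\lambda|\nabla u_0|^2\ge c\quad\text{on }\bar\Omega.$$
Let $\Phi_t$ be the flow of $-\nabla u_0$. It maps $\bar\Omega$ into itself for $t\ge0$, and
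$$\int_0^\infty|\nabla u_0|^2\circ\Phi_t\,dt\le\max u_0-\min u_0.$$
Put
$$W_t=\exp\Big(-\int_0^t\Delta u_0\circ\Phi_s\,ds\Big),\qquad E_t=\exp\Big(\int_0^t\lambda_-(u_0)\circ\Phi_s\,ds\Big).$$
Then $E_t\ge1$ is nondecreasing in $t$, and $W_tE_t^N\le Ce^{-ct}$.

We claim that $|\nabla^k\Phi_t|\le C_k(1+t)^{k-1}E_t^k$ for $k\ge1$. The derivative $Z=\nabla^k\Phi_t$ solves
$$\dot Z=-(\nabla^2u_0\circ\Phi_t)Z+Q_k.$$
The propagator of the homogeneous equation from time $s$ to time $t$ has norm at most $E_t/E_s$. Since $Q_1=0$, the claim holds for $k=1$. For $k\ge2$, $Q_k$ is a sum, with bounded coefficients, of products of at least two lower derivatives of $\Phi_t$ of total order $k$. By induction $|Q_k|\lesssim(1+t)^{k-2}E_t^k$, and Duhamel's formula proves the claim.

Consequently, for $k\le N$,
$$|\nabla^k(W_t\,g\circ\Phi_t)|\lesssim(1+t)^kE_t^kW_t\lesssim(1+t)^Ne^{-ct}.$$
So $f_0=\int_0^\infty W_t\,g\circ\Phi_t\,dt$ is positive and belongs to $C^N(\bar\Omega)$. The semigroup property gives
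$$W_s\,f_0\circ\Phi_s=\int_s^\infty W_t\,g\circ\Phi_t\,dt.$$
Differentiating at $s=0$ yields $f_0\Delta u_0+\nabla u_0\cdot\nabla f_0=g$. Hence $u_0=u_{f_0}$. ∎

## 6. Proof of Theorem 2

In case (b), take $f_0$ from Proposition 11. In both cases write $u_0=u_{f_0}$. We use perturbations that oscillate across streamlines and vary slowly along them.

**A forward bound.** Let $f=f_0+a$ with $a\in C_c^\infty(\Omega)$, $|a|\le f_0/2$ and $\|a\|_{C^1}\le1$. Let $v\in H^2\cap H_0^1$ solve $\nabla\cdot(f\nabla v)=u_f-u_0$. By [2, Thm 8.12], $\|v\|_{H^2}\lesssim\|u_f-u_0\|$ uniformly in $a$. Since $\nabla\cdot(f\nabla(u_f-u_0))=-\nabla\cdot(a\nabla u_0)$, we have
$$\|u_f-u_0\|^2=\int a\,\nabla u_0\cdot\nabla v.$$
Therefore
$$\|u_f-u_0\|\lesssim\sup_{\|v\|_{H^2}\le1}\Big|\int a\,\nabla u_0\cdot\nabla v\Big|.\tag{12}$$

**Coordinates.** There are smooth coordinates $(t,y)\in[0,1]\times[0,1]^{d-1}$ on a compact part of $\Omega$, and a smooth function $\mu$, such that for $a$ supported there
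$$\int a\,\nabla u_0\cdot\nabla v\,dx=\int a\,\mu\,\partial_tv\,dt\,dy .$$
In case (a), apply the flow-box theorem at a point where $\nabla u_0\ne0$. In case (b), rescale a small cube $[0,r]^d$ on which $u_0=c_0+c_1x_1^2$. Then $\mu$ is a constant multiple of $t$.

**Hypotheses.** Let $1/h$ be a large integer. Put $L=1$ in case (a) and $L=\lfloor\log_2(1/h)\rfloor$ in case (b). Fix nonzero $\zeta\in C_c^\infty((\frac12,1))$ and $\psi\in C_c^\infty((0,1)^{d-1})$.

Let $0\le j<L$ and $i\in\{0,\dots,h^{-1}-1\}^{d-1}$. There are $D=Lh^{1-d}$ such pairs. For $\omega\in\{0,1\}^D$ and a small constant $\epsilon>0$, define
$$a^0_\omega=\frac{\epsilon h^\alpha}{\sqrt L}\sum_{j,i}\omega_{ji}\,2^{j/2}\zeta(2^jt)\,\psi(y/h-i),\qquad a_\omega=h^2\partial_{y_1}^2a_\omega^0 .$$
The summands have disjoint supports, so
$$\|a_\omega-a_{\omega'}\|^2\asymp\epsilon^2h^{2\alpha}\,\frac{\#\{(j,i):\omega_{ji}\ne\omega'_{ji}\}}{D}.\tag{13}$$

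Since $2^j\le1/h$, we have $\|a_\omega\|_{W^{k,p}}\lesssim\epsilon h^{\alpha-k}$ for each integer $k\ge0$. This holds for every $p$ in case (a), and for $p=2$ in case (b). For an integer $k>\alpha$, interpolation gives
$$\|a_\omega\|_{C^1}\lesssim\|a_\omega\|_{B^\alpha_{p,1}}\lesssim\|a_\omega\|_{L^p}^{1-\alpha/k}\|a_\omega\|_{W^{k,p}}^{\alpha/k}\lesssim\epsilon .$$
So for small $\epsilon$, each $f_\omega=f_0+a_\omega$ lies in $\mathcal U_p(f_0,\eta)$ and (12) applies.

**Information.** Integrating by parts once in $t$ and twice in $y_1$,
$$\int a_\omega\,\mu\,\partial_tv=-h^2\int\Big[\partial_ta^0_\omega\;\partial_{y_1}^2(\mu v)+a^0_\omega\;\partial_{y_1}^2(v\,\partial_t\mu)\Big].$$
In case (a), $\|a_\omega^0\|+\|\partial_ta_\omega^0\|\lesssim\epsilon h^\alpha$. In case (b), $\mu$ is a multiple of $t$, and $\|a_\omega^0\|+\|t\,\partial_ta_\omega^0\|\lesssim\epsilon h^\alpha$. In both cases (12) gives $\|u_{f_\omega}-u_0\|\lesssim\epsilon h^{\alpha+2}$. In either observation model, therefore,
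$$\mathrm{KL}(P_{f_\omega},P_{f_0})=n\|u_{f_\omega}-u_0\|^2\lesssim n\epsilon^2h^{2\alpha+4}.$$

Choose $h$ with $nh^{2\alpha+d+3}\asymp L$. The divergences are then at most $C\epsilon^2D$.

By the Varshamov–Gilbert lemma [16, Lemma 2.9], there are more than $2^{D/8}$ vectors $\omega$, including $0$, at pairwise Hamming distance at least $D/8$. By (13), the corresponding conductivities are $c\epsilon h^\alpha$-separated in $L^2$. For small $\epsilon$, the divergences are at most $\frac1{16}\log 2^{D/8}$. The multiple-testing bound [16, Thm 2.5] then gives
$$\mathcal R_n(\mathcal U_p(f_0,\eta))\gtrsim h^\alpha\asymp(L/n)^\gamma .$$
Since $L=1$ in case (a) and $L\asymp\log n$ in case (b), Theorem 2 follows. ∎

## 7. Proof of Corollary 3

For Hölder balls, combine Theorem 1(a) and Theorem 2(a), with $p=\infty$ and $f_0=1$. For Sobolev balls, combine Theorems 1(b) and 2(b), using $B^\alpha_{2,1}\subset H^\alpha\subset B^\alpha_{2,\infty}$. In both cases the class contains $\mathcal U_p(f_0,1)$ once $M$ is large.

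Now suppose all critical points of $u_{f_0}$ are nondegenerate. By the Schauder estimates, $u_f$ is uniformly $C^2$-close to $u_{f_0}$ on a small $H^\alpha$ ball around $f_0$. So $\nabla u_f$ is uniformly bi-Lipschitz on fixed small balls around the critical points of $u_{f_0}$, and bounded away from zero elsewhere. Thus
$$|\{|\nabla u_f|\le t\}|\lesssim\min(1,t^d)\le t^2.$$
Theorem 1(c) with $\kappa=1$ and Theorem 2(a) give the rate $n^{-\gamma}$. ∎
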